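\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newcommand{\F}{\mathcal F}
\newcommand{\E}{\mathbb E}
\newcommand{\T}{\mathbb T}
\newcommand{\C}{\mathbb C}
\newcommand{\En}{\mathcal E}
\newcommand{\Few}{\operatorname{Few}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\negl}{\mathrm{negl}}
\numberwithin{equation}{section}

\begin{document}

\title[Simple spectrum of the Pascal adic]{The Pascal adic transformation has simple spectrum for almost every parameter}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
M\'ela and Petersen asked whether the Pascal adic transformation has simple spectrum for its Bernoulli measures. We prove that it does for almost every value of the parameter. The proof follows a typical spectral frequency from scale to scale. We show that the frequency can reveal where a path lies in Pascal's triangle, and that the towers near that place can then be merged into a single cyclic space.
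\end{abstract}

\maketitle

\section{Introduction}

The Pascal adic transformation $T$ sends each infinite path in the graph of Pascal's triangle to the next path with the same tail. It occurs in work of Hajian, Ito and Kakutani \cite{HIK}, and Vershik \cite{V82} made it a basic example of his theory of adic transformations. Its nonatomic ergodic measures are the Bernoulli measures $\mu_p$, $0<p<1$. These systems are totally ergodic with zero entropy \cite{MP}, they are loosely Bernoulli \cite{JR}, and their ergodic sums have self-similar corrections \cite{JRV}.

Their spectra have been harder to reach. Vershik conjectured weak mixing (see \cite{V11,V15}), and Adams and Petersen \cite{AP} studied the related distribution of binomial-coefficient multiples of irrationals. At the end of \cite{MP}, M\'ela and Petersen ask whether the spectrum is simple. We know of no earlier bound on the multiplicity for any $p$. The classical bounds \cite{Ch} come from approximation by a bounded number of towers. Here about $\sqrt n$ towers share the space at level $n$, and M\'ela and Petersen expect that even local rank one fails.

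\begin{thm}\label{main}
For Lebesgue almost every $p\in(0,1)$, the Koopman operator of $T$ on $L^2(\mu_p)$ has simple spectrum.
\end{thm}

For these $p$, every bounded operator commuting with the Koopman operator is a function of it. Hence the measure-preserving maps commuting with $T$ are invertible and form an abelian group, and two invariant $\sigma$-algebras with the same spectral type coincide. The theorem holds whenever $p$ has the two arithmetic properties of Section \ref{arith}. \emph{It does not cover $p=1/2$.} We neither use nor prove weak mixing.

Here is the plan. A frequency $\theta$ is \emph{resonant} if most of the binomial coefficients along a stretch of the path are nearly annihilated by $\theta$ modulo $1$. Away from resonance, the correlation at time $t$ comes only from pairs of paths which differ at few levels (Proposition \ref{corr}). This lets a polynomial in the Koopman operator select a narrow strip of the triangle (Proposition \ref{locate}), and a second polynomial collapse the towers in that strip to one cyclic vector (Proposition \ref{merge}). Such a collapse happens at a rate controlled by a certain energy (Proposition \ref{collapse}). If the multiplicity were at least two, the energy would be bounded below (Proposition \ref{energy}), and collapses would occur infinitely often.

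Several ideas are borrowed. The martingale scheme is that of purification of quantum trajectories, due to Maassen and K\"ummerer \cite{MK}. The statistic which locates the path combines Peyri\`ere's test for Riesz products \cite{Pey} with the diffusive tubes used for directed polymers \cite{CV,La}. Lemma \ref{EK} is a form of the Erd\H os--Kahane argument \cite{Er,So}. Lemma \ref{dio} uses Wronskians of sparse polynomials as in \cite{KPT}. The induction on scales in Lemma \ref{trees} follows the pattern of Dyatlov and Jin \cite{DJ}.

\section{The Pascal adic transformation}

\subsection{Tiles and kinks}
Let $X=\{0,1\}^{\mathbb N}$, let $\mu=\mu_p$ give the symbol $1$ mass $p$, and put $q=1-p$. We identify $x$ with the path whose vertex $x^l$ at level $l$ is $(a,b)$, where $a$ and $b$ count the ones and zeros among $x_1,\dots,x_l$. The transformation is
\[T(0^i1^j10x')=1^j0^i01x'.\]
Put $Ug=g\circ T^{-1}$ and $e(\theta)=e^{2\pi i\theta}$. For $\theta\in\T=\mathbb R/\mathbb Z$, $\|\theta\|$ is the distance to $0$. We write $\sigma_g$ for the spectral measure of $g$ on $\T$, and $\phi(U)$ for the functional calculus in which $e(t\theta)$ corresponds to $U^t$. Functions may take values in $\C^2$. The \emph{mass} of $g$ on a set is the integral of $|g|^2$ over it.

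A vertex $v=(a,b)$ has \emph{height} $h(v)=\binom{a+b}a$ and \emph{abscissa} $\kappa(v)=aq-bp$. The paths agreeing with $x$ after the $l$th coordinate form an orbit segment of length $h(x^l)$, which we call a \emph{tile of type} $x^l$. A tile of type $(a,b)$ is a tile of type $(a,b-1)$ followed by one of type $(a-1,b)$. So the position of $x$ in its tile is the sum of $h(x^i-(0,1))$ over the $i\le l$ with $x_i=1$. In particular, changing $x_{l+1}x_{l+2}$ from $10$ to $01$ amounts to applying $T^{h(x^l)}$. This is the Kink Lemma of \cite{MP}.

Attach to $u=(a,b)$ the rational function $[u]=z^{-a}(1-z)^{-b}$. These functions satisfy Pascal's recurrence, and those on one level are linearly independent. So for a \emph{formal sum} $\gamma=\sum n_u[u]$ over nearby vertices far from the sides of the triangle, $h(\gamma)=\sum n_uh(u)$ depends only on the rational function $\gamma$. If $y=T^tx$, then $t=h(\gamma(x,y))$, where $\gamma(x,y)$ is the formal difference of the positions. It is the signed sum of $[u]$ over the unit squares between the two paths, each named by its corner $u$ of lowest level.

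\begin{lemma}\label{poles}
\textup{(a)} If $x\neq y$ first separate at level $l$ and finally merge at $(a,b)$, then $\gamma(x,y)$ has poles of orders $a-1$ at $0$ and $b-1$ at $1$, and a zero of order $l$ at $\infty$.

\textup{(b)} If $\gamma\ne0$ is a sum over vertices within distance $d$ of $(a,b)$, its pole orders at $0$ and $1$ are $a+O(d)$ and $b+O(d)$.
\end{lemma}

\begin{proof}
(a) There is just one square at level $l$. The squares with first coordinate $a-1$ all have the same sign, as do those with second coordinate $b-1$.

(b) The orders are at most $a+d$ and $b+d$. Their sum is at least the order of the zero at $\infty$, which is at least $a+b-2d$.
\end{proof}

\subsection{Scales}
From now on $N$ is a large power of $2$. The letters $c,C$ denote positive constants, depending on $p$, which may change from line to line. With $\ell=\log\log N$ we use the following parameters, rounded to integers:
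\begin{gather*}
D=\ell^{10},\quad D_1=C_1\log D,\quad J=De^{3D_1},\quad K=D^2J,\quad \Delta=K^9,\\
G=\log^2N,\quad W=G^5,\quad m=W^{10},\quad r=m^2,\quad Q=e^{\ell^5}.
\end{gather*}
The constant $C_1$ is fixed after Lemma \ref{thin}. The first line is bounded by a power of $\ell$. For any constants,
\[\Delta^C\ll G,\qquad G^C\ll e^{\ell^2},\qquad Q^C\ll e^{cD},\qquad e^{\Delta^C}\ll N^c .\]
A quantity $O(e^{-cG})$ is called \emph{negligible} and written $\negl$.

A vertex is \emph{central} if $N/2\le\log h(v)\le3N$ and $|\kappa(v)|\le CN^{0.6}$. Until the proof of Theorem \ref{main}, all functions are supported on tiles of central type, and we follow paths for at most $N^{0.1}$ steps. For central $v$ and $|\omega|\le N^{0.1}$,
\begin{equation}\label{ratio}
h(v+\omega)=h(v)\,p^{-\omega_1}q^{-\omega_2}\,(1+O(N^{-1/4})),
\end{equation}
and the probabilities of passing through $v$ and through $v+\omega$ are asymptotically equal. The distance between types of tiles is measured by their abscissas. A \emph{strip} is the set of vertices with abscissa in a given interval. We use freely the local limit theorem and Gaussian tail bounds for the random walk $\kappa(x^l)$.

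For a \emph{scale} $s$, let $l_s(x)$ be the largest even $l$ with $h(x^l)\le e^s$, and let $v_s(x)$ be the vertex at that level. The corresponding tile is the \emph{$s$-tile} of $x$. These tiles partition each orbit, and central ones have length $\asymp e^s$. Let $\F_s$ be generated by $l_s$ and $x_1,\dots,x_{l_s}$. A function is $\F_s$-measurable when it depends only on the type of the $s$-tile and the position in it. Given $\F_s$, the next two coordinates are conditioned on an event of probability at least $c$, and the later ones are independent with the original law. We call $g$ \emph{$n$-local} if $g(x)$ depends only on the $\F_n$-classes of the points $T^jx$, $|j|\le e^n$.

If the $s$-tile of $x$ is $\{T^jx_0:0\le j<h\}$, put
\[A_sg(\theta)=\frac1h\sum_jg(T^jx_0)e(j\theta),\qquad \|g\|_s^2=\frac1h\sum_j|g(T^jx_0)|^2 .\]
Both are functions of $x$, and $\E$ will denote integration in $x$.

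By \cite{MV}, if $\Theta\subset\T$ is $\delta$-separated, the Gram matrix of the vectors $(e(j\theta))_{0\le j<h}$, $\theta\in\Theta$, differs from $hI$ by at most $1/\delta$ in norm. This gives the large sieve: if $g$ is supported in an interval of length $h'$ of the tile, then
\begin{equation}\label{sieve}
\sum_{\theta\in\Theta}|A_sg(\theta)|^2\le\frac{h'+1/\delta}{h}\,\|g\|_s^2 .
\end{equation}

A path has a \emph{kink} at a vertex $u$ of even level if it passes through $u$ and $u+(1,1)$. We call $g$ \emph{symmetric above $s$} if it is unchanged by interchanging the two coordinates of any kink at a level $\ge l_s$. Every $\F_s$-measurable function is symmetric above $s$. For symmetric $g$, a tile of type $u+(1,1)$ contains two adjacent tiles of type $u$ carrying the same values. Together they produce the factor $1+e(\theta h(u))$, and $|\cos\pi y|\le e^{-\|y\|^2/2}$. Optional stopping, going down the triangle, therefore gives
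\begin{equation}\label{swap}
|A_{s'}g(\theta)|\le\E\Big[\,|A_\tau g(\theta)|\exp\Big(-\tfrac12\sum_u\|\theta h(u)\|^2\Big)\ \Big|\ s'\text{-tile}\Big].
\end{equation}
Here $\tau\in[s,s']$ is any random scale such that $\{\tau=n\}$ is determined by the $n$-tile, and $u$ runs over the kinks between $v_\tau$ and $v_{s'}$.

\begin{lemma}\label{local}
Let $g$ be $\F_s$-measurable, let $s\le s'\le s''$, and put $\delta=Ce^{-c(s''-s')}$.

\textup{(a)} The part $g''$ of $g$ within $e^{s'}$ of the ends of the $s''$-tiles has norm at most $\delta\|g\|$.

\textup{(b)} If $\phi$ is a trigonometric polynomial of degree at most $e^{s'}$, then $\phi(U)$ acts on $g'=g-g''$ tile by tile. In particular $\phi(U)g'$ is $\F_{s''}$-measurable and $A_{s''}(\phi(U)g')=\phi A_{s''}g'$.

\textup{(c)} If $0\le\Phi\le1$ has Lipschitz constant $O(e^{s'})$, then
\[\Big|\int\Phi\,d\sigma_g-\E\int\Phi\,h\,|A_{s''}g|^2d\theta\Big|\le\delta\|g\|^2 .\]
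\end{lemma}

\begin{proof}
Near an end of a tile, all coordinates between the scales $s'+C$ and $s''$ are equal. This gives (a), and (b) is immediate. For (c), approximate $\Phi$ by its Fej\'er mean of degree $e^{(s'+s'')/2}$, write that mean as $|\phi|^2$, and apply (a) and (b).
\end{proof}

Thus $\phi(U)g$, with $|\phi|\le1$, is measurable up to a negligible error at a scale $G$ above the degree of $\phi$. We shall use this without comment.

\subsection{Observing the frequency}\label{observe}
Let $k_n$ be a power of a Dirichlet kernel, of $L^2$ norm $1$ and degree at most $Ce^n\log^2n$, such that $|k_n|^2$ has mass $O(e^{-c\log^2n})$ outside $\|\theta\|\le e^{-n}$. Given $g$ of norm $1$, choose $\theta$ with law $\sigma_g$. For $n$ in some set of integers, observe $\vartheta_n=\theta+\eta_n$, where the $\eta_n$ are independent with densities $|k_n|^2$.

Given the observations up to $n$, the law of $\theta$ is $\sigma_{g_n}$. Here the \emph{state} $g_n$ is the normalization of $\prod_{j\le n}k_j(\vartheta_j-\cdot)(U)\,g$. By Parseval's formula, for any bounded $\phi$,
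\begin{equation}\label{avg}
\begin{gathered}
\text{the expectation of }|\phi(U)g_n(x)|^2\text{ is a fixed average}\\
\text{of the numbers }|\phi(U)g(T^jx)|^2,\ |j|\le e^{n+3\ell}.
\end{gathered}
\end{equation}
Outside a negligible event, $\vartheta_n$ determines any function of $\theta$ with Lipschitz constant $e^{n-G}$ up to a negligible error.

\section{Two properties of almost every parameter}\label{arith}

\begin{lemma}\label{dio}
For almost every $p$ and all large $N$ the following holds. Let $\gamma\ne0$ be a formal sum with at most $K^2$ terms, over central vertices, whose coefficients and mutual distances are at most $e^{K^2}$. Then $|h(\gamma)|\ge e^{-\Delta}\min h(u)$, the minimum being over its terms.
\end{lemma}

\begin{proof}
Consider the polynomials $f=\sum_{i\le k}n_im_i\ne0$, where $m_i=z^{a_i}(1-z)^{b_i}$, $0\le a_i,b_i\le Ce^k$ and $|n_i|\le e^k$. We claim that, for almost every $p$ and all large $k$,
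\[|f(p)|\ge e^{-Ck^4}\min_im_i(p).\]
Renumber so that $m_1,\dots,m_j$ is a basis of the span of the $m_i$, and $f$ is not in the span of $m_2,\dots,m_j$. The Wronskian of $f,m_2,\dots,m_j$ is a nonzero multiple of that of $m_1,\dots,m_j$. So it equals
\[m_1\cdots m_j\,(z(1-z))^{-j(j-1)/2}\varrho(z),\]
with a polynomial $\varrho\ne0$ of degree at most $k^2$. The Wronskian has integer coefficients, so the leading coefficient of $\varrho$ is an integer.

There are at most $(Ce^k)^{3k}$ choices of $f$. By the Borel--Cantelli lemma, for large $k$ the point $p$ is at distance at least $\delta=e^{-5k^2}$ from the zeros of every $f$ and every $\varrho$. Then $|\varrho(p)|\ge\delta^{k^2}$ and $|f^{(i)}(p)|\le(Ce^k/\delta)^i|f(p)|$, and the same bound holds for the derivatives of each $m_j$. Expanding the Wronskian proves the claim.

Take $k=K^2$. Order the terms of $\gamma$ by height, and cut them into blocks wherever consecutive heights have ratio above $e^\Delta$. Blocks that vanish formally contribute nothing. By the claim and \eqref{ratio}, the highest remaining block has absolute value at least $e^{-\Delta/2}$ times its smallest height. The lower blocks contribute at most $ke^{k-\Delta}$ times that height.
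\end{proof}

\begin{lemma}\label{EK}
For almost every $p$ there are $\epsilon,c>0$ with the following property. Let $\beta_1,\beta_2,\dots$ be independent, with values $p^{-2},(pq)^{-1},q^{-2}$ and probabilities $p^2,2pq,q^2$. For all large $M$, with probability at least $1-e^{-cM}$, every $y_0\in[e^{-cM},e^{cM}]$ admits at least $\epsilon M$ indices $j<M$ such that $\beta_{j+1}=(pq)^{-1}$ and $y_j=y_0\beta_1\cdots\beta_j$ satisfies $\|y_j\|\ge\epsilon$.
\end{lemma}

\begin{proof}
Let $p$ range over a compact interval $I\subset(0,1)\setminus\{1/2\}$, and fix a small $\delta>0$. Let $j_1<j_2<\cdots$ be the indices $j\le M-2$ with $\beta_{j+1}=\beta_{j+2}=(pq)^{-1}$. For a suitable $g_0$, the gaps longer than $g_0$ in this sequence, including the two at the ends, have total length at most $\delta M$, except with exponentially small probability. Fix a word of steps with this property.

Suppose that the conclusion fails for some $p\in I$ and $y_0\in[e^{-\delta M},e^{\delta M}]$. Let $Z_i$ be the pair of integers nearest to $y_{j_i}$ and $y_{j_i+1}$, and let $\epsilon_i$ be the larger rounding error. Start at the first $i$ with $y_{j_i}\ge C$. There are at most $e^{C\delta M}$ choices for this $i$ and $Z_i$.

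The ratio of the entries of $Z_i$ determines $pq$, hence $p$, to within $C\epsilon_i/y_{j_i}$. So $Z_i$ predicts the next pair of real numbers to within $C^g\epsilon_i$, where $g=j_{i+1}-j_i$. There are thus at most $C^g$ choices for $Z_{i+1}$. There is only one if $g\le g_0$ and $\epsilon_i,\epsilon_{i+1}<\epsilon$, provided that $\epsilon$ is small in terms of $g_0$. At most $4\epsilon M$ transitions violate the second condition. For small $\epsilon$ there are therefore at most $e^{C\delta M}$ sequences $(Z_i)$.

The last pair determines $p$ to within $e^{-c'M}$, with $c'$ independent of small $\delta$. So the bad $p$ for this word have measure at most $e^{-c'M/2}$. Cut $I$ into $M$ intervals, on each of which the law of the word varies by a bounded factor. It follows that the probability of failure has exponentially small integral over $I$. Markov's inequality and the Borel--Cantelli lemma finish the proof.
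\end{proof}

For the rest of the paper $p$ is an irrational number satisfying both lemmas.

\section{Resonance}

For $D_1\le M\le D$, the \emph{window} $(s,M)$ of a path consists of its kinks $u$ with $s<\log h(u)<s+M$. Put
\[H_{s,M}(\theta)=\sum_u\Big(1-\frac{\log h(u)-s}M\Big)\|\theta h(u)\|^2 ,\]
the sum being over the window. Write $R_M=c_0M$ and $R=R_D$. The window is \emph{regular} if $H_{s,M}(\eta)>4\epsilon_0M$ whenever $e^{-s-3R_M}\le\|\eta\|\le e^{-s+3R_M}$. By Lemma \ref{EK} and \eqref{ratio}, we can fix small $c_0,\epsilon_0>0$ so that, given $\F_s$, the window is irregular with probability at most $e^{-cM}$.

We call $\theta$ \emph{resonant in} $(s,M)$ if the window is regular and $H_{s,M}(\theta)\le\epsilon_MM$. Here $\epsilon_D=\epsilon_0$, and $\epsilon_M=c_0\epsilon_0/10$ for $M<D$. Since $\sqrt{H_{s,M}}$ is subadditive,
\begin{equation}\label{gap}
\begin{gathered}
\text{two points resonant in $(s,M)$ are at distance}\\
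\text{less than $e^{-s-3R_M}$ or more than $e^{-s+3R_M}$.}
\end{gathered}
\end{equation}
So the resonant set consists of short, widely separated \emph{clumps}. The resonant part of a function is measured by
\[b_s(g)=\E\sup_\Theta\sum_{\theta\in\Theta}|A_sg(\theta)|^2,\]
where $\Theta$ runs over the $e^{-s}$-separated sets of points resonant in $(s,D)$. Note that $\sqrt{b_s}$ is a seminorm, bounded by $C\|g\|$.

The next lemma says that resonance is hard to enter.

\begin{lemma}\label{descent}
Let $s=s_0<\dots<s_k=s'$, with steps between $R_M/2$ and $R_M$, and let $g$ be symmetric above $s$. Let $\Theta$ be an $e^{-s'}$-separated set, determined by the $s'$-tile, of points resonant in $(s',M)$. Suppose that $\Xi_i$ is $\F_{s_i}$-measurable and bounds $\sum_{\theta\in\Theta'}|A_{s_i}g(\theta)|^2$ for every $e^{-s_i}$-separated $\Theta'\subset\Theta$.

Let $\Theta^*$ consist of the points of $\Theta$ which are resonant in all the windows $(s_i,M)$. Then $\Theta^*$ is $e^{-s+3R_M}$-separated, and for $\theta\in\Theta$
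\[|A_{s'}g(\theta)|\le\E\big[1_{\Theta^*}(\theta)\,|A_sg(\theta)|\ \big|\ s'\text{-tile}\big]+\varepsilon(\theta),\]
where $\E\sum_{\theta\in\Theta}\varepsilon(\theta)^2\le Ce^{-cM}\sum_{i<k}\E\,\Xi_i$.
\end{lemma}

\begin{proof}
Apply \eqref{swap}, stopping at the largest $s_i$ at which $\theta$ is not resonant, or at $s$ if there is none. By \eqref{gap} and downward induction, the points resonant at $s_{i+1},\dots,s_k$ are $e^{-s_{i+1}+3R_M}$-separated. In particular, the points stopped at $s_i$ are $e^{-s_i}$-separated.

Suppose that $\theta$ is stopped at $s_i$ and that this window is regular. Beyond $s_{i+1}$, the weights in $H_{s_i,M}$ are at most $1-c_0/2$ times those in $H_{s_{i+1},M}$. So the kinks between $s_i$ and $s_{i+1}$ contribute at least $c_0\epsilon_MM/2$, and the exponential factor in \eqref{swap} is at most $Ce^{-cM}$. If the window is irregular, we use that this has probability at most $e^{-cM}$ given $\F_{s_i}$. The Cauchy--Schwarz inequality now bounds $\varepsilon$.
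\end{proof}

If $g$ is $\F_s$-measurable we may take $\Xi_i=C\|g\|_{s_i}^2$, and we get
\begin{equation}\label{sustain}
b_{s'}(g)\le2b_s(g)+e^{-cD}\|g\|^2\qquad(s+D\le s'\le s+Q^2).
\end{equation}
We call such a $g$ \emph{dispersed} if $b_s(g)\le e^{-cD}\|g\|^2$. Later constants may depend on this $c$.

A subset of $\T$ is \emph{$(n,M)$-thin} if it lies within $e^{-n-M}$ of an $e^{-n}$-separated set.

\begin{lemma}\label{thin}
Let $D_1\le M\le R$, and let $g$ be $\F_{n-5D}$-measurable. Let $\{X_\alpha\}$ be a partition of $X$ into unions of $(n+D)$-tiles. Let $Y\subset\T$, let $Y^+$ be its $e^{-n+4D}$-neighborhood, and let $\mathcal S_\alpha\subset Y$ be $(n,M)$-thin. Then
\[\sum_\alpha\sigma_{g1_{X_\alpha}}(\mathcal S_\alpha)\le CDe^{-cM}\sigma_g(Y^+)+Cb_{n-2D}(g)+e^{-cD}\|g\|^2 .\]
\end{lemma}

\begin{proof}
Let $\Theta_\alpha$ be the separated set for $\mathcal S_\alpha$, taken within $e^{-n}$ of $Y$, and write $\Theta=\Theta_\alpha$ on $X_\alpha$. Put $H=e^{n+M}$. A multiple $\Phi$ of the square of a Fej\'er kernel has degree at most $H$, is at least $1$ on $\|\eta\|\le1/H$, and is at most $C(1+H\|\eta\|)^{-4}$. Write $\sum_{\theta\in\Theta_\alpha}\Phi(\cdot-\theta)=|\phi_\alpha|^2$. The images under $\phi_\alpha(U)$ of the pieces of $g$ on the $(n+M)$-tiles have bounded overlap. So the left side is at most
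\[CH\int\Phi(\eta)\ \E\sum_{\theta\in\Theta+\eta}|A_{n+M}g(\theta)|^2\,d\eta .\]
The range $\|\eta\|>e^{-n+D}$ contributes at most $e^{-D}\|g\|^2$. Fix any other $\eta$.

Choose a polynomial $0\le\phi\le1$ of degree at most $e^{n-3D}$ which is at least $1/2$ within $2e^{-n+D}$ of $Y$ and at most $e^{-cD}$ off $Y^+$. For $n-2D\le s\le n$, split $g=g'+g''$ as in Lemma \ref{local}, using the scales $n-3D$ and $s$. By \eqref{sieve}, sums of $|A_sg|^2$ over $e^{-s}$-separated subsets of $\Theta+\eta$ are at most
\[\Xi=C\|\phi(U)g'\|_s^2+C\|g''\|_s^2 .\]
This is $\F_s$-measurable, and $\E\,\Xi\le C\sigma_g(Y^+)+e^{-cD}\|g\|^2$.

Now use \eqref{swap} from $n+M$ to $n$. The points which are not resonant in $(n,M)$ contribute at most $Ce^{-cM}\E\,\Xi$. To the others apply Lemma \ref{descent}, from $n$ down to $n-2D$. Adding up the windows shows that a point of $\Theta^*$ has $H_{n-2D,D}\le\epsilon_0D$. So it is resonant in $(n-2D,D)$ unless that window is irregular, which has conditional probability at most $e^{-cD}$.
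\end{proof}

We fix $C_1$ so that the coefficient $CDe^{-cM}$ is at most $1/D$ when $M=D_1$.

\begin{lemma}\label{pulse}
Let $g$ be $n$-local, with negligible mass within $3e^n$ of the ends of the $(n+2G)$-tiles. Let $g^\circ$ be its restriction to the $n$-tiles lying farther than $e^n$ from the ends of their $(n+R)$-tile. Then $g^\circ$ is $\F_{n+R}$-measurable, and
\[b_s(g-g^\circ)\le e^{-cD}\|g\|^2+\negl\qquad(n+3G\le s\le n+Q^2).\]
If in addition $g$ is constant on the $(n-R)$-tiles and has mean zero on the $n$-tiles, then the same bound holds for $b_s(g)$.
\end{lemma}

\begin{proof}
Up to a negligible error, $g-g^\circ$ is the sum of pieces $g_j$, $n+R\le j<n+2G$. Here $g_j$ is the restriction of $g$ to the $n$-tiles within $e^n$ of an end of their $j$-tile but not of their $(j+1)$-tile. It is $\F_{j+1}$-measurable, and in each $(j+1)$-tile it occupies $O(1)$ intervals of length $O(e^n)$. By \eqref{sieve} and \eqref{gap}, $b_{j+1}(g_j)\le Ce^{-R}\|g_j\|^2$. Apply \eqref{sustain} and the triangle inequality.

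Under the additional hypotheses,
\[|A_{n+R}g^\circ(\theta)|\le C\min\big(e^n\|\theta\|,\ e^{R-n}/\|\theta\|\big)\,\|g\|_{n+R}.\]
In a regular window $0$ is resonant. So an $e^{-n-R}$-separated resonant set has at most one point within $e^{-n-4R}$ of $0$. Its other points are at distance at least $e^{-n+2R}$ from $0$ and from each other. Hence $b_{n+R}(g^\circ)\le Ce^{-R}\|g\|^2$, and \eqref{sustain} applies again.
\end{proof}

\section{Correlations}

\subsection{Trees}
A \emph{$0$-tree} is a single integer. A \emph{$(j+1)$-tree} is the union of two $j$-trees whose least elements are at a distance $\delta>0$ and whose diameters are at most $e^{-7D}\delta$. We call $\log\delta$ the scale of this branching. For a tree $\nu$, let $\hat\nu(\theta)$ be the mean of $e(t\theta)$ over $t\in\nu$.

A \emph{tree function on $[s,s']$} is a sum $\sum\lambda_i|\hat\nu_i|$, with $\lambda_i\ge0$ and $\sum\lambda_i\le1$, over $J$-trees all of whose branching scales lie in $[s,s']$. An \emph{error function} on $[s,s']$ is the maximum of at most $e^{\ell^2}$ tree functions. It takes values in $[0,1]$ and has Lipschitz constant $O(e^{s'})$.

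\begin{lemma}\label{trees}
Let $g$ be $\F_s$-measurable and dispersed. There is $E\subset\T$, with $\sigma_g(\T\setminus E)\le e^{-cD}\|g\|^2$, such that the following holds. If $B_1,\dots,B_L$ are error functions on subintervals of $[s+G,s+Q]$ separated by gaps of at least $G$, then
\[\int_EB_j\,d\sigma_g\le e^{-D/3}\|g\|^2,\qquad\int_E\prod_j(1+B_j)\,d\sigma_g\le2\|g\|^2 .\]
\end{lemma}

\begin{proof}
Let $\|g\|=1$ and $\sigma=\sigma_g$. For the integers $n$ in the given range, take nested dyadic partitions $\mathcal D_n$ of $\T$ into arcs of length $\asymp e^{-n+5D}$. After a suitable common rotation, for every $n$ the points within $e^{-n+4D}$ of the endpoints have measure at most $e^{-D/2}$.

Call $I\in\mathcal D_n$ \emph{bad} if some $(n,D_1)$-thin set carries more than $1/100$ of its measure. Let $Y$ be the union of the bad arcs. The thin sets in these arcs combine into a bounded number of thin sets. So Lemma \ref{thin} and \eqref{sustain} give $\sigma(Y)\le C\sigma(Y)/D+e^{-cD}$, and hence $\sigma(Y)\le e^{-cD}$. Let $E_n$ be the complement of all bad arcs of index at most $n$, and let $E=\bigcap E_n$.

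We claim that, for a $j$-tree $\nu$ with branching scales in $[n_1,n_2]$ and for $I\in\mathcal D_{n_1}$,
\[\int_{I\cap E_{n_2}}|\hat\nu|^2d\sigma\le\big((1-ce^{-2D_1})^j+Cje^{-2D}\big)\sigma(I).\]
Let $\delta$ be the top branching distance and $n=\lfloor\log\delta\rfloor$. Then $|\hat\nu|=\frac12|a+e(\delta\theta)b|$, where $a$ and $b$ are the transforms of the two subtrees, translated to start at $0$. They vary by $O(e^{-2D})$ on an arc of $\mathcal D_n$, so we may regard them as constant there. Outside a set $\|\delta\theta-\alpha\|\le e^{-D_1}$ we have
\[|\hat\nu|^2\le(1-ce^{-2D_1})\,\frac{|a|^2+|b|^2}2 .\]
That set is a union of at most four thin sets, so it carries at most $4/100$ of an arc that is not bad. The claim follows by induction on $j$.

For $j=J$ the claim gives $\int_{I\cap E_{n_2}}B\,d\sigma\le e^{-D/3}\sigma(I)$ for every error function $B$ on $[n_1,n_2]$. The error functions on earlier intervals are constant on $I$ up to negligible errors. So the factors of the product can be integrated out one at a time, starting from the last.
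\end{proof}

\begin{lemma}\label{pigeon}
A set of more than $e^{8DJ}$ integers, in which the ratio of the largest to the smallest distance is at most $e^{3\Delta}$, contains a $J$-tree.
\end{lemma}

\begin{proof}
Any two points form a $1$-tree. Suppose that a set contains a $j$-tree, $j\ge1$, but no $(j+1)$-tree. Take a $j$-tree of least diameter $d_0$, starting at $t_0$. Every $j$-tree of diameter $d$ then starts within $e^{7D}d$ of $t_0$. So no $j$-tree lies in an interval shorter than $d_0$, or shorter than $e^{-7D}$ times its distance from $t_0$. The set is covered by $Ce^{7D}\Delta\le e^{8D}$ such intervals. Now use induction on $j$.
\end{proof}

\subsection{The correlation formula}
Fix a scale $s$ and an integer $t$ with $e^{s+W/3}\le|t|\le e^{s+W}$. The \emph{top tiles} are those of scale $\log|t|+K$. Two paths \emph{disagree} at a level if their vertices at that level differ. Let $\Few(t)$ be the set of $x$ such that $x$ and $T^tx$ lie in the same top tile and disagree at fewer than $K$ levels above their $(s+2G)$-tiles.

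\begin{proposition}\label{corr}
Let $\mathcal Z$ be a strip of width at most $20m$, and let $X_1,X_2$ be unions of tiles of scale $\log|t|-K$. There is an error function $B$ on $[s+G,\log|t|]$, formed from $G^{O(1)}$ tree functions, with the following property. For every $\F_s$-measurable $g$ supported on $s$-tiles with type in $\mathcal Z$,
\[\Big|\int_{X\setminus\Few(t)}(g1_{X_1})\cdot\overline{(g1_{X_2})\circ T^t}\,d\mu\Big|\le CW\int B\,d\sigma_g+e^{-cD}\|g\|^2 .\]
\end{proposition}

\begin{proof}
By Lemma \ref{local}(a) we may discard the $x$ for which $x$ and $T^tx$ lie in different top tiles. For each remaining $x\notin\Few(t)$, go down through the scales from $\log|t|-K$ to $s+2G$ in steps of length at most $1$. Stop at the first scale $n$ for which the paths disagree at $K$ or more levels above their $n$-tiles $I$ and $I'$. The resulting sets $I\cap T^{-t}I'$ partition the domain of integration, and the indicator factors are constant on each of them.

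Let $w,w'$ be the types of $I,I'$, and let $g_w$ be the finite sequence of values of $g$ on a tile of type $w$. The overlap contributes $\sum_jg_w(j)\overline{g_{w'}(j+t')}$. Here $t'=t+h(\gamma)$, where $\gamma$ is the formal difference of the positions of $I$ and $I'$. There are $O(K)$ disagreements, so $\gamma$ has $O(K)$ terms, of heights at least $e^{n-CK}$. The integral is therefore
\[\sum_{n,w,w'}\ \sum_{t'}\nu_{n,w,w'}(t')\sum_jg_w(j)\overline{g_{w'}(j+t')}\]
for certain positive measures $\nu_{n,w,w'}$ which do not depend on $g$. Only $G^{O(1)}$ triples matter. By Lemma \ref{dio}, the atoms of each measure are $e^{n-2\Delta}$-separated, and equal values of $t'$ come from equal $\gamma$. Let $\beta_w$ be the measure of the set of first points of $n$-tiles of type $w$. A tile overlaps boundedly many others, so the total mass of $\sum_{w'}\nu_{n,w,w'}$ is at most $C\beta_w$. The same holds with $w$ and $w'$ exchanged.

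\emph{The atoms are small.} Fix a top tile, and consider all its overlaps with given $n,w,w',t'$. Represent two of them by the first points $(x,y)$ and $(\tilde x,\tilde y)$ of their tiles. Then $\gamma(x,\tilde x)=\gamma(y,\tilde y)$. By Lemma \ref{poles}(a), $x$ and $\tilde x$ finally merge at the same vertex as $y$ and $\tilde y$. So this vertex lies on both $x$ and $y$.

Read downward from the top, the paths $x$ in question thus form a branching family which never branches at a level where $x$ disagrees with its partner $y$. Each member passes at least $K-1$ such levels, and each downward step has probability at most $1-c$. So the family fills a proportion at most $e^{-cK}$ of the top tile. Nearby types have comparable measures. Hence any one atom contributes at most $G^{O(1)}e^{-cK}\|g\|^2$.

\emph{Decomposition into trees.} Cut the range of $t'$ into $O(e^D)$ intervals of length $e^{n-D}$. In each interval, subtract from $\nu_{n,w,w'}$ multiples of uniform measures on $J$-trees, removing at least one atom each time. By Lemma \ref{pigeon} we can continue until at most $e^{8DJ}$ atoms remain. Since $K=D^2J$, all the remaining atoms together contribute at most $e^{-D}\|g\|^2$.

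A tree $\nu$ of weight $\lambda$ contributes at most
\[\frac\lambda2\int|\hat\nu|\,\big(|\hat g_w|^2+|\hat g_{w'}|^2\big)\,d\theta .\]
Collecting the trees which involve $w$ at scale $n$ gives $C\beta_w$ times a tree function. Let $B_n$ be the maximum of these tree functions over $w$. Scale $n$ contributes at most $C\,\E\int B_n\,h\,|A_ng|^2d\theta$. The Lipschitz constant of $B_n$ is $O(e^{n-D})$, so Lemma \ref{local}(c) applies. Take $B=\max_nB_n$.
\end{proof}

\subsection{Pairs with few disagreements}
We keep the notation of Proposition \ref{corr}, and consider only paths whose $s$-tile has type in $\mathcal Z$.

\begin{lemma}\label{exact}
Suppose that $t=h(\gamma_0)$. Assume that $\gamma_0$ has at most $K$ terms, with coefficients at most $e^K$, at vertices of height between $e^{s+W/3}$ and $e^{s+W}$ lying within distance $e^{K^2/2}$ of $\mathcal Z$. Then $\gamma(x,T^tx)=\gamma_0$ for $x\in\Few(t)$, and the two paths have the same coordinates below scale $s+3G$.
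\end{lemma}

\begin{proof}
Between the scales $s+3G$ and $s+4G$ there is a run of $cG/K$ consecutive levels at which the paths agree. Let $\gamma$ be the formal difference of the positions of their tiles at the bottom level $l$ of the run. Then $|h(\gamma_0-\gamma)|<h(x^l)$, while all terms of $\gamma_0-\gamma$ have height at least $e^{cG/K}h(x^l)$. By Lemma \ref{dio}, $\gamma=\gamma_0$. So the two points have the same position in their tiles at level $l$.
\end{proof}

The \emph{row} at scale $s'$ about the abscissa $k_0$ is the set of vertices with $|\kappa(v)-k_0|\le2m$ and $s'<\log h(v)\le s'+C$. Here $C$ is so large that no central path can jump over this range of heights. A row has $O(m)$ vertices.

\begin{lemma}\label{false}
Let $\mathcal R$ be the row at scale $s+W/2$ about $k_0$, and let $\mathcal Z$ have width $2m$ and distance at least $4m$ from $k_0$. If $g$ is as in Proposition \ref{corr} and $\|g\|=1$, then, uniformly,
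\[\sum_{v\in\mathcal R}\int_{\Few(\pm h(v))}|g|^2=o(1),\qquad\sum_{v\ne v'\in\mathcal R}\int_{\Few(h(v)-h(v'))}|g|^2\le Cm\Delta^2 .\]
\end{lemma}

\begin{proof}
Say that $x$ \emph{matches} an integer $t\neq0$ if $|t-h(\gamma)|\le e^{-\Delta^3}|t|$ for a sum $\gamma$ of $O(K)$ terms $\pm[u]$, with each $u$ within $O(K)$ of the path. Every $x\in\Few(t)$ matches $t$, even with error at most $N^{-10}|t|$ and with all heights at most $e^{CK}|t|$.

\emph{Matching fixes the location.} Suppose that $x$ matches $t$ by $\gamma$ and $x'$ matches $t'$ by $\gamma'$. We allow two cases. Either $t'=t$, and we put $\omega=0$; or $t$ is $h(v)$ or $h(v)-h(v')$, and $t'$ is its translate by a vector $\omega$ within the row. We claim that
\begin{equation}\label{loc}
\kappa(v_{\log|t'|}(x'))-\kappa(v_{\log|t|}(x))=\kappa(\omega)+O(\Delta^2).
\end{equation}
Write $\gamma^\omega$ for the translate of $\gamma$. Choose two intervals of scales, of length $2\Delta$, which contain no term of $\gamma^\omega$ or $\gamma'$. Take one above and one below $\log|t|$, at distances between $\Delta$ and $\Delta^2$ from it. By Lemma \ref{dio}, the terms above the upper interval cancel formally in each sum. By \eqref{ratio} and Lemma \ref{dio}, the parts of $\gamma^\omega$ and $\gamma'$ between the two intervals are equal, and they are not zero. Lemma \ref{poles}(b) gives \eqref{loc}.

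Thus one path matches at most $C\Delta^2$ translates of a given $t$. There are $O(m)$ differences $v-v'$, so the second estimate follows.

\emph{The first estimate.} If $\mathcal Z$ is within $e^{K^2/2}/2$ of $k_0$, the sets $\Few(\pm h(v))$ contain none of our paths. Indeed, Lemmas \ref{exact} and \ref{poles}(a) would force such a path through $v$. So assume that $\mathcal Z$ is farther away.

For each $t=h(v)$ that occurs, fix one sum $\gamma$ arising from $\Few(\pm t)$. Cut it at an interval of scales of length $\Delta^{10}$ which contains no terms and lies between $\log t-\Delta^{11}$ and $\log t$. Let $\gamma_1$ be the upper part, and put $t_2=t-h(\gamma_1)$. Call $v$ \emph{sharp} if $|t_2|\le N^{-3}t$.

There is at most one sharp vertex. Suppose that $v$ and $v+\omega$ are both sharp. By \eqref{ratio} and Lemma \ref{dio}, their upper parts are $\gamma_1$ and $\gamma_1^\omega$. For $u=(a,b)$ we have
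\[\log\frac{h(u+\omega)}{h(u)}=\omega_1\log\frac{a+b}a+\omega_2\log\frac{a+b}b+O(|\omega|^2/N).\]
This varies by $G^{O(1)}/N$ over the terms $u$ of $\gamma_1$. So $h(\gamma_1^\omega)/h(\gamma_1)$ equals $h(u+\omega)/h(u)$ up to a relative error $e^{CK}/N$. On the other hand, $|\kappa(\omega)|\ge c$, since $\omega$ joins two vertices of one row and $p$ is irrational. So the displayed quantity at $v$ differs from its value at $u$ by at least $ce^{K^2/2}/N$. This contradicts sharpness. By \eqref{loc}, the one sharp vertex contributes $O(\Delta^2/\sqrt W)$.

Suppose that $v$ is not sharp, and let $x'\in\Few(\pm t)$ have the sum $\gamma'$. Inside the chosen interval, take a subinterval of length $2\Delta$ containing no term of $\gamma'$. By Lemma \ref{dio}, the part of $\gamma'$ above it equals $\gamma_1$. So the rest of $\gamma'$ matches $t_2$. By \eqref{loc}, the path must visit two prescribed sets of $O(\Delta^2)$ vertices, at the scales $\log t$ and $\log|t_2|$. These scales differ by at least $\Delta^{10}/2$ and at most $3\log N$.

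Condition on $v_s$ and on the vertex visited at scale $\log t$. Except with negligible probability, the slope between them is close to that of a typical path. The hypergeometric local bound then gives probability $O(\Delta^2/\Delta^5)$ for the lower visit. By \eqref{loc} again, the probabilities of the upper visits have sum $O(\Delta^2)$ over $v$. The total is $O(1/\Delta)$.
\end{proof}

\section{Locating and merging the towers}

\subsection{Locating the path}
Fix a scale $s$ and a central abscissa $k_0$. Let $g^{(\rho)}$ be the restriction of $g$ to the $s$-tiles with $|\kappa-k_0|\le\rho$. Put $L=m^2/W^2$. Over $3LW$ scales, the abscissa of a path moves by less than $m/10$, except with negligible probability.

\begin{proposition}\label{locate}
There is a trigonometric polynomial $\psi$, with $|\psi|\le1$ and degree at most $e^{s+2LW}$, such that for every $\F_s$-measurable $g$:

\textup{(a)} $\|\psi(U)(g-g^{(5m)})\|\le\negl\cdot\|g\|$;

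\textup{(b)} if $g=g^{(5m)}$ is dispersed and $\|g\|\le100\|g^{(m)}\|$, then $\|\psi(U)g\|^2\ge c\|g\|^2/m$.
\end{proposition}

\begin{proof}
Put $s_j=s+jW$. For $1\le j\le L$, let $\mathcal R_j$ be the row at scale $s_{j-1}+W/2$ about $k_0$, and put
\[S_j(\theta)=\sum_{v\in\mathcal R_j}e(\theta h(v)),\qquad S=\sum_j\operatorname{Re}S_j .\]
Call a central $s$-type $w$ \emph{far} if $|\kappa(w)-k_0|>5m$, and let $\mathcal Z_w$ be the strip of width $2m$ centered at it. Let $B_j^w$ be the maximum of the error functions given by Proposition \ref{corr} at scale $s_{j-1}$ for this strip. The maximum is over the times $h(v)$ and $h(v)-h(v')$ with $v\ne v'$ in $\mathcal R_j$.

Let $g$ be as in (b), with $\|g\|=1$. Apply Proposition \ref{corr} at scale $s_{j-1}$, bounding the errors by Lemma \ref{trees}. Together with Lemma \ref{exact}, this gives
\[\langle U^{h(v)}g,g\rangle=\int_{\Few(h(v))}|g|^2+O(e^{-cD})\qquad(v\in\mathcal R_j).\]
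The set $\Few(h(v))$ contains the paths which pass through $v$ and continue with $10$. Hence $\int S\,d\sigma_g\ge c_1L$ for a constant $c_1>0$. Since $|S|\le CmL$, the set where $S\ge c_1L/2$ has measure at least $c/m$.

By Lemma \ref{trees}, the set where $\sum_jB_j^w>G$ for some far $w$ has measure at most $e^{-cD}+2N2^{-G}$. So $\sigma_g(E_1)\ge c/m$, where
\[E_i=\Big\{S\ge\frac{c_1L}{i+1},\ \ \max_w\sum_jB_j^w\le iG\Big\}\qquad(i=1,2).\]
All these functions have Lipschitz constant at most $e^{s+LW}$. So we can choose $\psi$ negligibly close to $1$ on $E_1$ and to $0$ off $E_2$. This proves (b).

For (a), it suffices to show that $\sigma_g(E_2)$ is negligible when $\|g\|=1$ and $g$ is supported on one far type $w$. Observe the frequency at the scales $s_j-W/4$, as in Section \ref{observe}. The $j$th observation determines
\[\xi_j=\operatorname{Re}S_j-mW^2B_j^w\]
up to a negligible error. By \eqref{avg}, Lemma \ref{local} and Markov's inequality, outside a negligible event the $j$th state is negligibly close to an $\F_{s_j}$-measurable function supported in $\mathcal Z_w$.

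Condition on the first $j-1$ observations, and let $\beta$ be the conditional mean of $B_j^w$. By Proposition \ref{corr} and Lemma \ref{false}, the conditional mean of $\xi_j$ is at most $o(1)-\frac12mW^2\beta$. Its conditional second moment is at most $Cm\Delta^2+Cm^2W^4\beta$. For $\lambda=m^{-3/2}$, the conditional mean of $e^{\lambda\xi_j}$ is therefore at most $1+o(\lambda)$.

Stopping at the first exceptional state, we find that $\sum\xi_j\ge c_1L/4$ has probability at most $e^{-c\lambda L}+\negl$. This is negligible, because $\lambda L=W^3$. The inequality $\sum\xi_j\ge c_1L/4$ holds on $E_2$, because $mW^2G\ll L$.
\end{proof}

\subsection{Merging nearby towers}
A $\C^2$-valued function $g$ is \emph{$\epsilon$-cyclic} if $\|g-\Gamma(U)\xi\|\le\epsilon\|g\|$ for some scalar $\xi\in L^2(\mu)$ and some bounded measurable $\Gamma:\T\to\C^2$.

\begin{proposition}\label{merge}
Let $g$ be $\C^2$-valued, $\F_s$-measurable, and supported in a strip of width $20m$. Suppose that $\int B\,d\sigma_g\le e^{-cD}\|g\|^2$ for every error function $B$ on $[s+G,s+W]$. Then there is a trigonometric polynomial $\chi$, with $|\chi|\le1$ and degree at most $e^{s+W}$, such that $\|\chi(U)g\|^2\ge e^{-\ell^3}\|g\|^2$ and $\chi(U)g$ is $\frac1{10}$-cyclic.
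\end{proposition}

\begin{proof}
Let $\|g\|=1$. Choose $v^*$ at scale $s+W/2+O(1)$, with abscissa within $1$ of the $s$-type carrying the most mass. Let $d=\lceil C_2\ell\rceil$, with $C_2$ large. Let $\mathcal J$ be the set of vertices $k\le v^*-(1,1)$ which lie $d$ levels below $v^*$. By the local limit theorem, the masses of $g$ on the paths through the various $k\in\mathcal J$ are all comparable to one number $\rho\ge G^{-O(1)}$.

A path through $k\in\mathcal J$ has a last vertex $v$ in the rectangle $\{u\le v^*\}$, of the form $v^*-(i,0)$ or $v^*-(0,i)$. Let $X_{kv}$ be the set of paths with given $k$ and $v$. Let $Z(k,v)$ be the number of lattice paths from $k$ to $v$. Put $Z=Z(k,v)$ on $X_{kv}$, and $Z=1$ outside these sets.

With $M=100^d$, define
\[\chi(\theta)=\prod_{k\in\mathcal J}\Big(\frac{1+e(\theta h(k))}2\Big)^M .\]
Then $|\chi|^2=\sum_\gamma a_\gamma e(\theta h(\gamma))$, where $\gamma$ runs over integer combinations of the $[k]$, $k\in\mathcal J$. The coefficients are nonnegative and have sum $1$. Moreover $a_0\ge e^{-C\ell^2}$, and $a_\gamma=(1+o(1))a_0$ when the coefficients of $\gamma$ are at most $2^d$.

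By Lemma \ref{poles}(a), if $y\ne x$ and $\gamma(x,y)$ is such a combination, then $x$ lies in some $X_{kv}$ and $y$ differs from $x$ only between $k$ and $v$. Conversely, for each of these $Z(k,v)-1$ paths $y$, the sum $\gamma(x,y)$ is such a combination, with coefficients at most $2^d$. Let $\varphi$ be a bounded function which is constant on each $X_{kv}$ and on the complement of their union. Proposition \ref{corr} and Lemma \ref{exact} now give
\begin{equation}\label{norm}
\|\chi(U)(\varphi g)\|^2=(1+o(1))\,a_0\int|\varphi g|^2Z\,d\mu+O(e^{-cD}).
\end{equation}

The part of $\int|g|^2Z\,d\mu$ coming from a vertex $v$ at distance $i$ from $v^*$ is at most $C\rho\,\Sigma_{d-i}$, and for $v=v^*$ it is comparable to $\rho\,\Sigma_d$. Here
\[\Sigma_d=\sum_a\binom da^2p^aq^{d-a}\asymp\frac{(\sqrt p+\sqrt q)^{2d}}{\sqrt{d+1}} .\]
For large $C_2$ we have $\rho\,\Sigma_d\to\infty$, so the paths which miss $\mathcal J$ do not matter. The terms of $\Sigma_d$ concentrate at $a\sim\alpha d$, where $\alpha=\sqrt p/(\sqrt p+\sqrt q)$.

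Let $\mathcal K$ consist of the $k=v^*-(a,d-a)$ with $|a-\alpha d|\le d^{2/3}$. Let $\mathcal V$ consist of the $v$ with $i\le i_0$. For a large constant $i_0$, the pairs in $\mathcal K\times\mathcal V$ carry all but $10^{-4}$ of $\int|g|^2Z\,d\mu$. For these pairs $Z(k,v)/Z(k,v^*)\to\lambda_v$, where $\lambda_v$ is $\alpha^i$ or $(1-\alpha)^i$. Put $\varphi=\lambda_vZ(k,v^*)/Z(k,v)$ on the corresponding $X_{kv}$, and $\varphi=0$ elsewhere. By \eqref{norm},
\[\|\chi(U)(g-\varphi g)\|\le\tfrac1{20}\|\chi(U)g\| .\]

Let $\hat g_k$ be the polynomial whose coefficients are the values of $g$ on a tile of type $k$. Let $I_v$ be the set of first points of the tiles of type $v$ whose paths leave the rectangle at $v$. Then
\[g1_{X_{kv}}=(P_{kv}\hat g_k)(U)\,1_{I_v},\]
where $P_{kv}(\theta)$ is the sum of $e(o\theta)$ over the $Z(k,v)$ positions $o$ of tiles of type $k$ in a tile of type $v$. Decompose the tile of type $v$ at the level of $\mathcal J$. All pieces except possibly the first and the last have types in $\mathcal J$. So each $o$ is a number $o_v$, independent of $k$, plus a sum of at most $2^d$ heights from $\mathcal J$.

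Let $Y$ be the set where $\|\theta h(k)\|\le M^{-1/3}$ for all $k\in\mathcal J$. Off $Y$ we have $|\chi|\le\exp(-cM^{1/3})\ll a_0$. On $Y$,
\[P_{kv}(\theta)=e(o_v\theta)\,Z(k,v)\,(1+O(2^dM^{-1/3})).\]
Put
\[\Gamma=1_Y\,\chi\sum_{k\in\mathcal K}Z(k,v^*)\hat g_k,\qquad\xi=\sum_{v\in\mathcal V}\lambda_vU^{o_v}1_{I_v}.\]
Applying \eqref{norm} to each $g1_{X_{kv}}$, we see that $\Gamma(U)\xi$ differs from $\chi(U)(\varphi g)$ by $o(\|\chi(U)g\|)$.
\end{proof}

\subsection{Energy}
For each central type $V$ of $(n+G)$-tiles, let $1_V$ be the indicator of $\{v_{n+G}=V\}$. Choose a vertex $u_V$ of even level with $n<\log h(u_V)\le n+C$ and $|\kappa(u_V)-\kappa(V)|\le C$. Define
\[\En_V(g)=\|1_V\,(U^{h(u_V)}-1)g\|^2,\qquad\En_n(g)=\sum_V\En_V(g)\le C\|g\|^2 .\]

\begin{proposition}\label{collapse}
Let $g$ be $\C^2$-valued and $\F_n$-measurable, with $\|g\|=1$ and $\En_V(g)\ge N^{-10}$. There is a trigonometric polynomial $\psi_V$, with $|\psi_V|\le1$ and degree at most $e^{n+2r^2}$, such that:

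\textup{(a)} $\|\psi_V(U)g\|^2\ge e^{-2\ell^3}\En_V(g)$;

\textup{(b)} $\psi_V(U)g$ is $\frac16$-cyclic;

\textup{(c)} $\psi_V(U)$ maps the restriction of $g$ to any set of $n$-types farther than $rG$ from $V$ to a negligible function.
\end{proposition}

\begin{proof}
\emph{Step 1: a function whose modulus varies.} Put $f_0=\frac12(U^{h(u_V)}-1)g$. It is $(n+C)$-local, and it is $\F_{n+G}$-measurable up to a negligible error. By the Kink Lemma, it vanishes on the set $X_0$ of paths which pass through $u_V$ and continue with $01$.

Among the $(n+G)$-types choose $w^*$ to maximize $\|1_wf_0\|^2e^{-|\kappa(w)-\kappa(V)|/r}$. Put $\lambda=\|1_{w^*}f_0\|^2$, so that $\lambda\ge\En_V(g)/4$. Then $w^*$ is within $Cr\log N$ of $V$, and
\[\|1_wf_0\|^2\le\lambda e^{|\kappa(w)-\kappa(w^*)|/r}\qquad\text{for all }w.\]
Let $f$ be the restriction of $f_0$ to the $n$-tiles within $rD^{2/3}$ of $w^*$. Then $\|f\|^2\le e^{CD^{2/3}}\lambda$. So errors of size $e^{-cD}\|f\|^2$ are also $O(e^{-cD}\lambda)$, with a smaller $c$. By the Gaussian tail bound, $f_0-f$ has mass at most $e^{-D}\lambda$ on the tiles within $3r$ of $w^*$, at any scale between $n+G$ and $n+2r^2$.

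Put $n_1=n+r^2$. Let $X'$ be the union of the $n_1$-tiles of one type $V'$ at bounded distance from $w^*$. The set $\{v_{n+G}=w^*\}$ fills a proportion at least $c/r$ of each of these tiles. We claim that there is a second such set on which the mean of $|f|^2$ is at most a quarter as large. If $w^*$ is within $C_3r$ of $V$, take $X_0$. Otherwise take $\{v_{n+G}=w'\}$, where $w'$ lies at distance about $C_3r$ from $w^*$ in the direction of $V$. This works for a large constant $C_3$, by the choice of $w^*$. Hence
\begin{equation}\label{var}
\int_{X'}\Var\big(\|f\|_n\ \big|\ n_1\text{-tile}\big)\,d\mu\ge c\lambda/r .
\end{equation}

\emph{Step 2: removing the resonant waves.} On each $n_1$-tile, let $\Theta$ contain one point from each clump of the window $(n_1,D)$, chosen as a function of the window. On the tiles of $X'$, let $\zeta$ be $f$ minus its orthogonal projection onto the sequences $e(-j\theta)$, $\theta\in\Theta$. Put $\zeta=0$ off $X'$. In this definition we replace $f$ by its $\F_{n+G}$-measurable approximation, so that $\zeta$ is symmetric above $n_1$ and $\F_{n_1+2D}$-measurable.

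Write $f=f^\circ+(f-f^\circ)$ by Lemma \ref{pulse}. Apply Lemma \ref{descent} to $f^\circ$, from $n_1$ down to $n+C+R$. The set $\Theta^*$ is $e^{-n+R}$-separated. So we may pass to the $n$-tiles by the triangle inequality and use \eqref{sieve} there. Minkowski's inequality gives
\[\Big(\sum_{\theta\in\Theta}|A_{n_1}f(\theta)|^2\Big)^{1/2}\le(1+Ce^{-R})\,\E\big[\|f\|_n\ \big|\ n_1\text{-tile}\big]+\varepsilon,\]
with $\E\,\varepsilon^2\le e^{-cD}\lambda$. The normalized Gram matrix of the waves is $I+O(e^{-R})$. Together with \eqref{var}, this yields $\|\zeta\|^2\ge c\lambda/r$.

The function $A_{n_1}\zeta$ vanishes on $\Theta$, and the clumps have diameter at most $e^{-n_1-3R}$. Applying \eqref{sieve} to its derivative gives $b_{n_1}(\zeta)\le e^{-cD}\lambda$. Since $\|\zeta\|_s\le\|f\|_s$ for $s\ge n_1$, Lemma \ref{descent} gives the same bound for $b_s(\zeta)$ when $n_1+D\le s\le n_1+G$. Put $n_2=n_1+G$. By Lemma \ref{thin}, there is a constant $c_2>0$ such that
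\begin{equation}\label{zthin}
\sigma_\zeta(\mathcal S)\le e^{-c_2D}\lambda\qquad\text{for every $(n_2-2R,R)$-thin set }\mathcal S .
\end{equation}

\emph{Step 3: a dispersed spectral piece.} Put $\eta=e^{-c_2D/2}$, and divide $\T$ into arcs of length $\asymp e^{-n_2}$. There are $G^{O(1)}$ types $w$ of $n_2$-tiles which can carry $f$. Mark an arc if, for one of these $w$, it meets the resonant set of $(n_2,D)$ with probability at least $\eta$ given $v_{n_2}=w$.

By \eqref{gap}, each $w$ marks at most $2/\eta$ arcs in any interval of length $e^{-n_2+2R}$. So the $\frac12e^{-n_2+R}$-neighborhood of the marked arcs is a union of $G^{O(1)}/\eta$ sets as in \eqref{zthin}. Choose a polynomial $0\le\phi\le1$, of degree at most $e^{n_2}$, which is within $e^{-cD}$ of $0$ on the marked arcs and within $e^{-cD}$ of $1$ off that neighborhood. Put $f_1=\phi(U)f$ and $s=n_2+G$.

By \eqref{zthin}, $\langle f_1,\zeta\rangle=\|\zeta\|^2+O(e^{-cD}\lambda)$. So $f_1$ has mass at least $c\lambda/r$ on $X'$, and hence on the $s$-tiles within $CG$ of $V'$.

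We claim that $b_s(f_1)\le e^{-cD}\lambda$. By Lemma \ref{local}(b), only the values of $A_sf$ at unmarked points matter. Apply Lemma \ref{descent} to these points, from $s$ down to $n_2$. The points of $\Theta^*$ are resonant in $(n_2,D)$, and $A_{n_2}f$ depends only on $v_{n_2}$. So they contribute at most
\[\eta\,\E\sum_I\sup_{\theta\in I}|A_{n_2}f(\theta)|^2\le C\eta\|f\|^2,\]
where $I$ runs over the arcs. This proves the claim.

\emph{Step 4: locating and merging.} Choose $k_0$ to maximize
\[\|f_1^{(m)}\|^2e^{-|k_0-\kappa(V')|/m},\]
in the notation of Proposition \ref{locate}. Then $k_0$ is within $CmD^{2/3}$ of $V'$. The function $f_2=f_1^{(5m)}$ has mass at least $c\lambda/r$ and satisfies the hypotheses of Proposition \ref{locate}(b). With $\psi$ from that proposition, put $f_3=\psi(U)f_2$.

At scale $s+3LW$, up to a negligible error, $f_3$ is measurable and supported in a strip of width $20m$. Also $\sigma_{f_3}\le\sigma_{f_2}$ and $\|f_3\|^2\ge c\|f_2\|^2/m$. So Lemma \ref{trees} verifies the hypothesis of Proposition \ref{merge} for $f_3$. Let $\chi$ be the resulting polynomial, and put
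\[\psi_V(\theta)=\chi(\theta)\psi(\theta)\phi(\theta)\,\frac{e(\theta h(u_V))-1}2 .\]
By Proposition \ref{locate}(a) and the estimate on $f_0-f$ in Step 1,
\[\|\psi_V(U)g-\chi(U)f_3\|^2\le e^{-cD}\lambda .\]
This gives (a) and (b). A path starting farther than $rG$ from $V$ has negligible probability of lying within $5m$ of $k_0$ at scale $s$. So (c) also follows from Proposition \ref{locate}(a).
\end{proof}

\section{Simple spectrum}

\subsection{A lower bound for the energy}
A $\C^2$-valued function cannot have rank-one values, nearly scalar covariance, and nearly constant moduli in all directions. We turn this observation into a bound on the energy. Passing to a modulus removes the carrier frequency, so that Lemma \ref{pulse} applies.

\begin{proposition}\label{energy}
Let $g$ be $\C^2$-valued and $(n+3\ell)$-local, with $\|g\|=1$. Suppose that:
\begin{enumerate}
\item $g$ is negligibly close to an $\F_{n+G}$-measurable function;
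\item $\sigma_g$ has negligible mass outside an arc of length $2e^{-n}$;
\item $\|\int gg^*d\mu-\frac12I\|\le\frac1{10}$.
\end{enumerate}
Then $\En_{n'}(g)\ge cQ/(Ne^{2D_1})$ for $n+2Q\le n'\le n+3Q$.
\end{proposition}

\begin{proof}
Let $\mathbf a$ run over $(1,0)$, $(0,1)$, $(1,1)$ and $(1,i)$. The four functions $|\langle g,\mathbf a\rangle|^2$ determine the matrix $gg^*$ linearly. This matrix has rank at most one everywhere. So by (3), one of the functions $F=|\langle g,\mathbf a\rangle|$ has variance at least a constant $c_3>0$. Since $\En_{n'}(F)\le2\En_{n'}(g)$, it suffices to bound $\En_{n'}(F)$ from below.

Let $E_j$ denote averaging over the $j$-tiles, and put $\Lambda(i,j)=\|E_iF-E_jF\|^2$. This is additive in the interval $[i,j]$. By (2), $\|U^iF-F\|\le C|i|e^{-n}+\negl$. So $\|F-E_{j_0}F\|^2\le c_3/10$ for $j_0=n-C$. We first find $j_0\le j_1<j_2\le n+Q$ such that
\begin{equation}\label{range}
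\Lambda(j_1,j_2)\ge cQ/N,\qquad\Lambda(j_1-2G,j_2+2G)\le C\Lambda(j_1,j_2).
\end{equation}

If $\Lambda(j_0,n+Q)\ge c_3/10$, take $j_1=j_0$ and $j_2=n+Q$. Otherwise $\Var E_jF\ge c_3/2$ for $n+2G\le j\le n+Q$. For these $j$, up to a negligible error, $E_jF=\varphi(v_j)$ for a function $\varphi$ on types.

The Efron--Stein inequality \cite{St} bounds the variance of a function of independent variables by half the sum of its mean square changes under resampling of one variable. Only $O(N)$ coordinates affect $\varphi(v_j)$, and resampling one of them moves a central $v_j$ by a bounded distance. Two $j$-types at bounded distance each fill a proportion at least $c$ of some type of $(j+C)$-tile. Therefore
\[\Var E_jF\le CN\Lambda(j,j+C)+\negl .\]
It follows that $\Lambda(n+Q/3,n+2Q/3)\ge cQ/N$. Widen this interval repeatedly by $2G$ at both ends. The value of $\Lambda$ cannot double more than $C\log N$ times, so we reach \eqref{range}.

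Put $\zeta=E_{j_1}F-E_{j_2}F$. Each difference $E_jF-E_{j+1}F$ satisfies all the hypotheses of Lemma \ref{pulse} at the scale $\max(j,n+3\ell)+C$. There are at most $2Q$ of them and they are orthogonal, so
\[b_{n'-2D}(\zeta)\le e^{-cD}\|\zeta\|^2 .\]
For each type $V$ at scale $n'+G$, let $\mathcal S_V=\{\theta:\|\theta h(u_V)\|\le e^{-D_1}\}$. It is a bounded union of $(n',D_1)$-thin sets. By (1) and Lemma \ref{thin},
\[\sum_V\sigma_{\zeta1_V}(\mathcal S_V)\le C\|\zeta\|^2/D .\]

For any $f$, the function $f-E_jf$ is the coboundary of a function of norm at most $e^j\|f\|$. So it has spectral mass at most $C(\eta e^j)^2\|f\|^2$ on $\|\theta\|\le\eta$. Also $\|U^iE_jf-E_jf\|^2\le C|i|e^{-j}\|f\|^2$. So $E_jf$ has spectral mass at most $C\|f\|^2/(\eta e^j)$ on $\|\theta\|\ge\eta$.

Apply these two facts to $f=F1_V$, and put $\Omega=\{e^{-j_2-G}\le\|\theta\|\le e^{-j_1+G}\}$. Each $\sigma_{\zeta1_V}$ is negligible outside $\Omega$, and by \eqref{range}, $\sum_V\sigma_{F1_V}(\Omega)\le C\|\zeta\|^2$. Splitting each inner product according to $\mathcal S_V$, we obtain
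\[\|\zeta\|^2=\sum_V\langle F1_V,\zeta1_V\rangle\le\|\zeta\|\Big(\sum_V\sigma_{F1_V}(\T\setminus\mathcal S_V)\Big)^{1/2}+\frac{C\|\zeta\|^2}{\sqrt D}+\negl .\]
Finally,
\[\sigma_{F1_V}(\T\setminus\mathcal S_V)\le Ce^{2D_1}\|(U^{h(u_V)}-1)(F1_V)\|^2\le Ce^{2D_1}\En_V(F)+\negl\]
by Lemma \ref{local}(a). Hence $\|\zeta\|^2\le Ce^{2D_1}\En_{n'}(F)$, as required.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
We use L\'evy's conditional Borel--Cantelli lemma in the following form (see \cite{Fr}). If the $Y_i$ are nonnegative, uniformly bounded and adapted to a filtration $(\mathcal G_i)$, then $\sum Y_i$ and $\sum\E[Y_i\mid\mathcal G_{i-1}]$ almost surely converge or diverge together. In this subsection $\E$ and $\mathbb P$ refer to the observations.

Suppose that the spectrum is not simple. A countable dense family of cylinder functions spans almost every fiber of the spectral decomposition. So there is a $\C^2$-valued cylinder function $\mathbf f$ whose matrix spectral measure $\rho(\theta)\,d\sigma_{\mathbf f}(\theta)$ has rank two on a set of positive measure. After a linear change of $\mathbf f$, we may assume that $\|\mathbf f\|=1$ and that
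\[\mathcal M=\{\theta:\|\rho(\theta)-\tfrac12I\|\le\tfrac1{100}\}\]
has positive measure.

If $g=\phi(U)\mathbf f$ is $\frac15$-cyclic, then
\begin{equation}\label{dark}
\sigma_g(\mathcal M)\le\tfrac1{10}\|g\|^2 .
\end{equation}
To see this, choose a measurable unit vector $\mathbf a(\theta)$ orthogonal to $\Gamma(\theta)$. Then $\int\langle\rho\,\mathbf a,\mathbf a\rangle\,d\sigma_g\le\|g\|^2/25$, and the integrand is at least $0.49$ on $\mathcal M$.

Observe the frequency of $\mathbf f$ at all large integer scales. Let $\mathcal G_n$ be the filtration of the observations, let $g_n$ be the states, and put $P_n=\sigma_{g_n}(\mathcal M)$. The observations determine $\theta$, so $P_n\to1_{\mathcal M}(\theta)$ almost surely.

For $N\le n<2N$, the state $g_n$ is $(n+3\ell)$-local. Since $\mathbf f$ is bounded, \eqref{avg} shows that $g_n$ has negligible expected mass on noncentral tiles, and also within $e^{n+3\ell}$ of the ends of the $(n+G)$-tiles. By Markov's inequality and the Borel--Cantelli lemma, almost surely for all large $n$, the state is supported on central tiles up to a negligible error and satisfies (1) and (2) of Proposition \ref{energy}. We ignore these negligible errors below.

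Call $n$ a \emph{checkpoint} if it is a multiple of $r^3$ in $[N,2N-r^3]$, for some large dyadic $N$. We claim that at all large checkpoints
\begin{equation}\label{rate}
\mathbb P\big(P_{n+r^3}\le\tfrac12\ \big|\ \mathcal G_n\big)\ge e^{-\ell^4}\En_{n+G}(g_n)-N^{-5}.
\end{equation}
Discard the types with $\En_V(g_n)<N^{-10}$. Among the rest, choose a family of types at mutual distances above $3rG$ which carries a proportion $G^{-O(1)}$ of the remaining energy. Apply Proposition \ref{collapse} at scale $n+G$ to each of them, and put $\Psi_V=|\psi_V|^2$.

The observation at $n+r^3$ determines $\Psi_V(\theta)$ up to a negligible error. So \eqref{dark} gives $\E[\Psi_VP_{n+r^3}\mid\mathcal G_n]\le\frac18\E[\Psi_V\mid\mathcal G_n]$. Hence
\[\E\big[\Psi_V1_{\{P_{n+r^3}\le1/2\}}\ \big|\ \mathcal G_n\big]\ge\tfrac12\E[\Psi_V\mid\mathcal G_n]\ge ce^{-2\ell^3}\En_V(g_n).\]
Moreover $\sum_V\Psi_V\le1+\sum_{V\ne V'}\Psi_V\Psi_{V'}$, and the last sum has negligible conditional mean by Proposition \ref{collapse}(c). Summing over $V$ proves \eqref{rate}.

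On the event $\theta\in\mathcal M$ we have $P_n\le\frac12$ only finitely often. By \eqref{rate} and L\'evy's lemma, almost surely on this event
\begin{equation}\label{finite}
\sum_{n\text{ checkpoint}}e^{-\ell^4}\En_{n+G}(g_n)<\infty .
\end{equation}

Now take $\asymp N/Q$ disjoint blocks $[n,n+4Q]$ in each range $[N,2N]$. For such a block, let $Y$ be the average of $\En_{n'+G}(g_{n'})$ over the checkpoints $n'$ in $[n+2Q,n+3Q-G]$. There are more than $e^{\ell^4}$ of these checkpoints. So \eqref{finite} implies that $\sum Y<\infty$ on the event $\theta\in\mathcal M$. By L\'evy's lemma again, $\sum\E[Y\mid\mathcal G_n]<\infty$ there.

On the other hand, \eqref{avg} and Lemma \ref{local}(a) give
\[\E\big[\En_{n'+G}(g_{n'})\ \big|\ \mathcal G_n\big]=\En_{n'+G}(g_n)+\negl .\]
On the event $\theta\in\mathcal M$ we eventually have $P_n\ge0.99$, and then $g_n$ also satisfies (3) of Proposition \ref{energy}. Since $e^{2D_1}$ is a power of $\ell$, we get
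\[\E[Y\mid\mathcal G_n]\ge\frac{cQ}{N\ell^{C}} .\]
The blocks in $[N,2N]$ thus contribute at least $c(\log\log N)^{-C}$. The sum of these numbers over dyadic $N$ diverges. This contradicts $\sigma_{\mathbf f}(\mathcal M)>0$, and the theorem is proved. \qed

\section{Questions}

The proof gives a set of full measure but no explicit value of $p$. We expect simple spectrum for every $p$. For algebraic $p$ the proof of Lemma \ref{dio} breaks down, and one would have to use the error term in \eqref{ratio}, which we have discarded.

The case $p=1/2$ has a further difficulty. Since $h(a,b)=h(b,a)$, the statistic of Proposition \ref{locate} cannot distinguish a path from its mirror image. The two would have to be merged at the times when they meet on the axis of the triangle.

It would also be interesting to know whether the theorem extends to other orderings of the Pascal graph, and to the multinomial adics. In high dimension, independent paths need not meet infinitely often, and the statistic used here to locate a path no longer rises above its noise.

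\begin{thebibliography}{99}
\bibitem{Fr} D. Freedman, \emph{Another note on the Borel--Cantelli lemma and the strong law, with the Poisson approximation as a by-product}, Ann. Probab. 1 (1973), 910--925.
\end{thebibliography}

\end{document}
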